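# The Huang–Katz–Klemm conjecture for Weierstrass Calabi–Yau threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Huang, Katz and Klemm conjectured that the curve-counting partition function of an elliptic Calabi–Yau threefold, in any fixed base class, is a meromorphic Jacobi form with an explicit denominator. We prove this in all base classes for every smooth Weierstrass Calabi–Yau threefold of nonzero Euler characteristic, including the one over $\mathbb P^2$, and for the Schoen threefold. Quasimodularity and the holomorphic anomaly equation for Gromov–Witten invariants follow in all genera. The proof combines wall-crossing along a Farey sequence with a universal formula for blowing up the base.

## 1. Introduction

### 1.1 The conjecture

Let $S$ be a smooth complex projective surface and $L=-K_S$. A *Weierstrass Calabi–Yau threefold* is a smooth threefold $\pi:X\to S$ given by $v^2=x^3+g_4x+g_6$, with $g_i\in H^0(S,iL)$. Let $\sigma$ be the zero section, $F$ the fibre class, and $W=\sigma+\frac12\pi^*L$. We assume $S$ is rational, so $H^1(\mathcal O_X)=0$. This is automatic if $e(X)\ne0$ (Lemma 2.1). If $S$ is a rational elliptic surface, $X$ is a *Schoen threefold*.

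Let $P_{n,\gamma}$ be the stable pair invariants of $X$. For $\beta\in H_2(S,\mathbb Z)$ put
$$\mathsf{PT}_\beta=\sum_{\pi_*\gamma=\beta}\ \sum_nP_{n,\gamma}(-p)^nq^{W\cdot\gamma},\qquad Z_\beta=\frac{\mathsf{PT}_\beta}{\mathsf{PT}_0}\in\mathbb Q((p))((q^{1/2})).$$
By [Br], the Donaldson–Thomas series have the same quotient $Z_\beta$.

Write $p=e^{2\pi iz}$, $q=e^{2\pi i\tau}$ and $\Delta=\eta^{24}$. The ring of weak Jacobi forms of even weight with rational coefficients is $J=\mathbb Q[E_4,E_6,A,B]$ [EZ]. Here
$$A=(p-2+p^{-1})\prod_{j\ge1}\frac{(1-pq^j)^2(1-p^{-1}q^j)^2}{(1-q^j)^4},\qquad B=12\wp A=p+10+p^{-1}+O(q)$$
have index $1$ and weights $-2$ and $0$. Put $A_j=A(p^j,q)$ and $\iota(\beta)=\frac12\beta\cdot(\beta-L)$.

Huang, Katz and Klemm [HKK] conjectured that $Z_\beta$ is a meromorphic Jacobi form of weight $0$ and index $\iota(\beta)$, whose denominator is $\eta^{12L\cdot\beta}$ times an explicit product of the $A_j$.

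### 1.2 Previous results

The trace identities of Bryan, Kool and Young [BKY] were developed for this problem. They evaluate the Euler characteristic version of the series for the section class of a local elliptic surface [BK]. For compact threefolds, the strongest results I know are the following.

* Oberdieck and Shen [OSh] proved the elliptic transformation law for *reduced* classes $\beta$. Over $\mathbb P^2$ this means degree one.
* Oberdieck and Pixton [OP2] proved the modular law for the Schoen threefold, as an identity of formal series in the genus parameter. The analogous conjecture for primitive classes on $K3\times E$ is proved in [OP1, OSh].
* Fibre classes of K3 fibrations are determined by [MP2, KMPS, PT].

Greer [Gr] studies rational curves over lines in $\mathbb P^2$. Pioline and Schimannek [PS] derive modularity from the conjectural wave function property of the topological string.

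### 1.3 New results

For effective $\beta$ and $k\ge1$, let $m_k(\beta)$ be the largest $m$ such that $\beta-k(\beta_1+\dots+\beta_m)$ is effective or zero for some nonzero effective classes $\beta_i$.

**Theorem A.** *Let $X$ be a Weierstrass Calabi–Yau threefold with $e(X)\neq0$, or a Schoen threefold, and let $\beta$ be effective. Let $j_1,\dots,j_r$ be positive integers such that, for every $k$, at least $m_k(\beta)$ of them are divisible by $k$. Then*
$$Z_\beta=\frac{\varphi_\beta}{\eta^{12L\cdot\beta}\,A_{j_1}\cdots A_{j_r}},$$
*where $\varphi_\beta$ is a weak Jacobi form of weight $6L\cdot\beta-2r$ and index $\iota(\beta)+\sum j_i^2$.*

If $h_l$ are nef divisors with ample sum, the product $\prod_l\prod_{j=1}^{h_l\cdot\beta}A_j$ satisfies the hypothesis. This is the denominator of [HKK]. Over $\mathbb P^2$ we obtain, for every degree $d$,
$$Z_d=\frac{\varphi_d}{\eta^{36d}A_1\cdots A_d},\qquad \varphi_d\in J\ \text{ of weight }16d\text{ and index }\tfrac13d(d-1)(d+4).$$

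Let $F_{g,\beta}=\sum_{\pi_*\gamma=\beta}\mathrm{GW}_{g,\gamma}\,q^{W\cdot\gamma}$ and $G_2=-E_2/24$. The next statement was predicted in [AS, KMW].

**Corollary.** *For $X$ as in Theorem A and $\beta\ne0$, the series $\eta^{12L\cdot\beta}F_{g,\beta}$ is quasimodular of weight $2g-2+6L\cdot\beta$, and*
$$\frac{\partial F_{g,\beta}}{\partial G_2}=\beta\cdot(\beta-L)\,F_{g-1,\beta}+\sum_{\substack{g_1+g_2=g\\ \beta_1+\beta_2=\beta,\ \beta_i\ne0}}(\beta_1\cdot\beta_2)\,F_{g_1,\beta_1}F_{g_2,\beta_2}.$$

Theorem A rests on two further results. The first is the elliptic transformation law in all classes.

**Theorem B.** *Let $X$ be any Weierstrass Calabi–Yau threefold over a rational surface. For each $\beta$ there are $m,M\ge1$ and $f_i\in\mathbb Q((q^{1/2}))$ such that*
$$A_m^M\,Z_\beta=\sum_{i=0}^{N}f_i\,A^iB^{N-i},\qquad N=\iota(\beta)+Mm^2 .$$

**Theorem C.** *There are universal series $a_0=1,a_1,a_2,\ldots\in\mathbb Q((p))((q^{1/2}))$ with the following property. Let $S$ be a del Pezzo surface and $S'\to S$ the blow-up of a point, with exceptional curve $e$. Suppose $S'$ is del Pezzo or rational elliptic. Then Weierstrass Calabi–Yau threefolds $X\to S$ and $X'\to S'$ satisfy*
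$$Z^X_\beta=\sum_{m\ge0}a_m\,Z^{X'}_{\beta-me}.$$

Theorem B and [OP2] give Theorem A for the Schoen threefold. Theorem C reduces every other case to this one, provided the $a_m$ are Jacobi forms. We show that they are by applying the formula to fibre classes of a K3 fibration.

**Sources of the ideas.** Combining a Fourier–Mukai transform with wall-crossing is due to [OSh]. Section 3.2 adapts the rationality arguments of Bridgeland and Toda [Br, To2], and the use of successive re-expansions follows [BCR]. Theorem C describes the transition studied in [MV], using the absolute/relative comparison of [MP1]. Related physical ideas appear in [HLV, HKKW].

**Scope.** I do not prove the modular law for the remaining Weierstrass models with $e(X)=0$, and I do not treat fibrations with reducible fibres or without a section.

In [OSc] the conjecture is restated as a sum of fractions indexed by decompositions of $\beta$. Theorem A gives the pole orders of their common denominator. The literal sum form cannot hold in general: for twice a $(-1)$-curve, the fourth-order pole at $z=0$ would require a nonzero weak Jacobi form of index $-1$.

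## 2. Known results used in the proof

Put $p=e^{iu}$. Say that a Laurent series $H$ in $u$ is *Jacobi-like* of weight $w$ and index $N$ if its $u^j$-coefficient is quasimodular of weight $w+j$ and $\partial_{G_2}H=2Nu^2H$. The leading coefficient of such a series is modular. Bihomogeneous elements of $J$ are Jacobi-like [EZ, §3], and $A=-u^2+\cdots$, $B=12+\cdots$.

**(I) The Gopakumar–Vafa form.** The GW/PT correspondence [Pa] and the integrality and finiteness theorems [IP, DIW] give
$$\sum_\beta Z_\beta Q^\beta=\exp\Big(\sum_{\beta\ne0,\,g}F_{g,\beta}u^{2g-2}Q^\beta\Big)=\exp\Big(\sum_{\beta\neq0}\sum_{j\ge1}\frac1j\,\mathsf G_\beta(p^j,q^j)Q^{j\beta}\Big).\tag{2.1}$$
Each $q$-coefficient of $\mathsf G_\beta$ is a finite sum $\sum_{g\ge0}n_g(2-p-p^{-1})^{g-1}$. Hence the $q$-coefficients of $Z_\beta$ are rational functions invariant under $p\mapsto p^{-1}$. Their poles at primitive $k$-th roots of unity have order at most $2m_k(\beta)$.

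**(II) The Schoen threefold.** For a Schoen threefold, $\eta^{12L\cdot\beta}Z_\beta$ is Jacobi-like of weight $6L\cdot\beta$ and index $\iota(\beta)$. This is [OP2, Theorems 1 and 2, Corollary 1], with the $E_8$ variables of the fibre set to zero.

**(III) K3 fibre classes.** Let $S=\mathbb P^1\times\mathbb P^1$ with ruling class $f$, so that $X$ is the STU model. Write $\psi=2E_4E_6/(\Delta A)=\sum_n\psi_n(p)q^n$. Then
$$\mathsf G_{kf}=\sum_d\psi_{kd}(p)\,q^d\qquad(k\ge1).\tag{2.2}$$
This is the Gromov–Witten/Noether–Lefschetz correspondence [MP2, Theorem 1 and §5], evaluated with the KKV formula [PT] and the Noether–Lefschetz series $-2E_4E_6$. The latter is computed in [KMPS], as $-4E_4E_6$ for the resolved double cover.

We also need an elementary fact, in which $S$ is not assumed rational.

**Lemma 2.1.** *The class $L$ is nef. Hence $e(X)=-60L^2$ is nonzero if and only if $S$ is a weak del Pezzo surface.*

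*Proof.* Suppose $L\cdot C<0$ for an integral curve $C$. Then $g_4$ and $g_6$ vanish on $C$. Smoothness of $X$ at $x=v=0$ forces $dg_6\ne0$ at every point of $C$, so $C^2=6L\cdot C$. Adjunction gives $2p_a(C)-2=5L\cdot C\le-5$, which is impossible. ∎

## 3. The elliptic transformation law

We re-expand $Z_\beta$ across the circles $|p|=|q|^{l/k}$ one at a time. At each circle, a Fourier–Mukai transform turns the problem into one about sheaves of rank $k$.

Fix a very ample class $h$ on $S$ and an integer $M\ge1$. Let $Y$ be the preimage of a general curve $C\in|h|$. It is a smooth surface, and $K_Y$ is pulled back from $C$. For $E\in D^b(X)$, let $E_{\rm gen}$ be its restriction to the generic fibre of $\pi$. Call $E$ *vertical* if $E_{\rm gen}=0$.

### 3.1 Boundedness

Fix a geometrically stable bundle $V$ on the generic fibre, of coprime rank $r$ and degree $a$. By Atiyah's classification, $V$ is determined by its determinant. So $E_{\rm gen}\cong V$ is an open condition on torsion-free sheaves. Define
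$$b(E)=\tfrac12\big(\chi(\mathcal O_Y)-\chi(E|_Y,E|_Y)\big).$$
If $\operatorname{ch}E=(1,0,-\gamma,-n)$, then $b(E)=h\cdot\pi_*\gamma$.

For vertical $G$, write $c_1(G|_Y)=\rho_Y(G)F$ and $\chi_Y(G)=\chi(G|_Y)$. If $E'_{\rm gen}\cong V$ and $[E]=[E']-[G]$, Riemann–Roch gives
$$b(E)=b(E')+r\chi_Y(G)-a\rho_Y(G).\tag{3.1}$$
For a sheaf $G$ of dimension at most one, the increment is $r\,h\cdot\pi_*[G]\ge0$.

Take $\omega=W+\lambda\pi^*h$ with $\lambda\gg0$. Since $W^2=\frac14L^2F$, we have $\omega^2=Y\cdot\omega'$ for the ample class $\omega'=2\lambda W+(\lambda^2+L^2/(4h^2))\pi^*h$. The *bidegree* of $E$ is $(-\omega\cdot\operatorname{ch}_2E,\,-\operatorname{ch}_3E)$.

Call a collection of objects *Laurent* if:

* the first degree is bounded below;
* for each value of the first degree, the second is bounded below;
* the objects of each bidegree form a bounded family.

**Lemma 3.1.** *A torsion-free sheaf $E$ with $E_{\rm gen}\cong V$ has $b(E)\ge0$. Those with fixed $c_1$ and $b\le M$ form a Laurent collection.*

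*Proof.* For general $Y$, the sheaf $E_Y=E|_Y$ is torsion-free and stable on the general fibre. So the trace identifies $\operatorname{Hom}(E_Y,E_Y\otimes N)$ with $H^0(N)$ for $N=\mathcal O_Y$ and $N=K_Y$. It also maps $\operatorname{Ext}^1(E_Y,E_Y)$ onto $H^1(\mathcal O_Y)$. By Serre duality, $b(E)\ge0$.

The discriminant $\delta=2rc_2-(r-1)c_1^2$ of $E_Y$ equals $2b(E)+(r^2-1)\chi(\mathcal O_Y)$, so it is bounded above. Let $E_1,\dots,E_t$ be the Harder–Narasimhan factors of $E_Y$ for $\omega'$, with ranks $r_i$. Put
$$\xi_i=c_1(E_i)/r_i-c_1(E_Y)/r,\qquad x_i=\xi_i\cdot\omega',\qquad y_i=\xi_i\cdot F.$$
Bogomolov's inequality gives $\sum r_i\xi_i^2\ge-\delta/r$. The Hodge index theorem gives $\xi_i^2\le2x_iy_i/(\omega'\cdot F)$. Stability on the general fibre gives $\sum_{i\le j}r_iy_i\le-1/r$ for $j<t$, while $\sum_{i\le t} r_iy_i=0$. Summation by parts now yields
$$x_1-x_t\le(\omega'\cdot F)\,\delta/2 .$$
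Since $\omega^2=Y\cdot\omega'$, this bounds the maximal $\omega$-slope of $E$.

For torsion-free sheaves with fixed rank and $c_1$ and bounded maximal slope, $\omega\cdot\operatorname{ch}_2$ is bounded above. Moreover, those with $\omega\cdot\operatorname{ch}_2$ and $\operatorname{ch}_3$ bounded below form a bounded family [La, Theorems 4.4 and 5.1]. The lemma follows. ∎

### 3.2 Re-expansion in a fixed rank

Let $\mathcal C$ be the category of sheaves of dimension at most one, with slope $\chi(G)/(\omega\cdot[G])\in\mathbb Q\cup\{\infty\}$. We use four torsion classes in $\mathcal C$:

* $T_>$ consists of the sheaves whose Harder–Narasimhan slopes are all positive.
* $T_\ge$ consists of those whose slopes are all nonnegative.
* $T^f_\ge$ consists of the members of $T_\ge$ supported on fibres.
* $T^\pi$ consists of the sheaves with no nonzero map to a stable sheaf on a fibre with $\chi\le0$.

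The right orthogonal of $T^\pi$ consists of the sheaves supported on fibres with all slopes $\le0$. Indeed, any sheaf supported on a horizontal integral curve lies in $T^\pi$.

Fix $c\in H^2(X)$. For $T$ one of these classes or $0$, let $\mathcal P_{V,c}(T)$ consist of the complexes $E$ in degrees $0,1$ with $E_{\rm gen}\cong V$, $c_1(E)=c$, $b(E)\le M$, and
$$\mathcal H^0E\text{ torsion-free},\qquad\mathcal H^1E\in T,\qquad\operatorname{Hom}(T[-1],E)=0 .$$
These objects have $b\ge0$, by (3.1) and Lemma 3.1. They are also simple. An endomorphism is scalar on $\mathcal H^0E$, and after subtracting the scalar it factors through a map $\mathcal H^1E[-1]\to E$, which vanishes.

Put $\mathbf x^\gamma=\hat Q^{\pi_*\gamma}\hat q^{W\cdot\gamma}$. Let $\mathbf P_{V,c}(T)$ be the generating series of Behrend-weighted Euler characteristics of $\mathcal P_{V,c}(T)$, in which $E$ has monomial $\mathbf x^{-\operatorname{ch}_2E}\hat y^{-\operatorname{ch}_3E}$. The next two lemmas show that it is defined. All identities in this subsection are taken modulo terms with $b>M$.

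Let $N_{\gamma,n}$ be the Joyce–Song invariants of semistable sheaves in $\mathcal C$. For $\gamma\ne0$, duality and [JS, Theorem 6.16] give
$$N_{\gamma,n}=N_{\gamma,-n}=N_{\gamma,n+D\cdot\gamma}\quad\text{for every divisor }D.\tag{3.2}$$
Put $t_{\gamma,n}=(-1)^{rn-c\cdot\gamma-1}(rn-c\cdot\gamma)N_{\gamma,n}$.

**Lemma 3.2.** *For $T=T_>$, $T_\ge$ or $T^f_\ge$, the collection $\mathcal P_{V,c}(T)$ is Laurent and constructible in each bidegree, and*
$$\mathbf P_{V,c}(0)=\mathbf P_{V,c}(T)\exp\Big(\sum t_{\gamma,n}\mathbf x^\gamma\hat y^n\Big).$$
*The sum runs over the classes of nonzero semistable sheaves in $T$.*

*Proof.* Let $\mathcal B=\langle\mathcal C^\perp,\mathcal C[-1]\rangle$ be the tilt of $\operatorname{Coh}X$ at $\mathcal C$. Its objects form an open substack of the stack of complexes [BCR, §4]. The long exact cohomology sequence shows that $\mathcal C[-1]$ is a Serre subcategory of $\mathcal B$.

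Define $\mathcal Q$ like $\mathcal P(T)$, but omit the Hom condition. Each $E\in\mathcal Q$ is uniquely an extension with subobject $\mathcal H^0E\in\mathcal P(0)$ and quotient in $T[-1]$. Objects of $T[-1]$ have nonnegative bidegrees and are bounded in each bidegree. So $\mathcal Q$ is Laurent, and constructible in each bidegree.

Suppose $G[-1]\subset E$ with $G\in T$ and $E\in\mathcal Q$. The quotient $E'$ lies in $\mathcal Q$, because the torsion of $\mathcal H^0E'$ embeds in $G$ and so vanishes, as $E'\in\mathcal B$. By the Laurent property, only finitely many bidegrees of $G[-1]$ occur. Therefore $E$ has a unique maximal subobject in $T[-1]$, and the quotient lies in $\mathcal P(T)$. Conversely, every such extension with $b\le M$ lies in $\mathcal Q$.

It follows that $\mathcal P(T)$ is constructible, being the complement in $\mathcal Q$ of the extensions with $G\neq0$. In the completed motivic Hall algebra of $\mathcal B$ we obtain
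$$1_{\mathcal P(0)}*1_{T[-1]}=1_{\mathcal Q}=1_{T[-1]}*1_{\mathcal P(T)} .$$

By Harder–Narasimhan filtrations, $1_{T[-1]}$ is an ordered product over slopes $\mu$ of elements $\exp(\epsilon_\mu)$. By Joyce's no-poles theorem, $(\mathbb L-1)\epsilon_\mu$ is regular, and its integral has coefficients $-N_{\gamma,n}$ (see [Br, §6]). The integration map for $\mathcal B$ is a Poisson homomorphism [To2, §2] to the algebra with bracket
$$\{c_v,c_w\}=(-1)^{\chi(v,w)}\chi(v,w)\,c_{v+w}.$$
For $G$ of class $(\gamma,n)$ we have $\chi(G[-1],E)=rn-c\cdot\gamma$. So conjugation by $1_{T[-1]}$ integrates to multiplication by the stated exponential. ∎

**Lemma 3.3.** *The functor $\mathbb D=R\mathcal Hom(-,\mathcal O_X)$ identifies $\mathcal P_{V,c}(T_>)$ with $\mathcal P_{V^\vee,-c}(T_\ge)$, and $\mathcal P_{V,c}(T^\pi)$ with $\mathcal P_{V^\vee,-c}(T^f_\ge)$.*

*Proof.* Let $\mathcal R$ consist of the $E\in\mathcal B$ with $\mathcal H^0E$ torsion-free and $\operatorname{Hom}(\mathcal O_x[-1],E)=0$ for all points $x$. We first show that $\mathbb D$ preserves $\mathcal R$.

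By Serre duality, $E\in\mathcal R$ has Tor-amplitude in $[-1,1]$. Hence so does $\mathbb DE$, which gives $\operatorname{Hom}(\mathcal O_x[-1],\mathbb DE)=0$. Since $\mathcal H^1E$ has codimension at least two, $\mathcal H^{-1}\mathbb DE=0$ and $\mathcal H^0\mathbb DE\subset(\mathcal H^0E)^\vee$. Since $E$ is locally free away from a curve, $\mathcal H^1\mathbb DE\in\mathcal C$. Thus $\mathbb DE\in\mathcal R$.

Within $\mathcal R$, the conditions involving $T$ say that $\operatorname{Hom}(G[-1],E)=0$ for pure one-dimensional $G\in T$, and $\operatorname{Hom}(E,G[-1])=0$ for $G\in T^\perp\subset\mathcal C$. For pure $G$ we have $\mathbb D(G[-1])=\mathcal Ext^2(G,\mathcal O_X)[-1]$. This operation preserves supports and negates slopes. So $\mathbb D$ exchanges the two conditions as claimed. ∎

**Proposition 3.4.** *Let $\mathbf E=\exp\big(\sum_{\pi_*\gamma=0,\,n>0}t_{\gamma,n}\mathbf x^\gamma\hat y^n\big)$ and $m_0=2\cdot M!$. Then, coefficient by coefficient,*
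$$(1-\hat y^{m_0})^{2M}\,\mathbf P_{V,c}(0)\,\mathbf E^{-1}=(1-\hat y^{m_0})^{2M}\,\mathbf P_{V,c}(T^\pi).$$

*Proof.* Put $\mathbf L=\mathbf P_{V,c}(T_>)$. Duality sends $\hat y$ to $\hat y^{-1}$. So by the two lemmas, the $\mathbf x$-coefficients of $\mathbf L$ are Laurent polynomials in $\hat y$. Lemma 3.2 gives
$$\mathbf P_{V,c}(0)\mathbf E^{-1}=\mathbf L\exp\Big(\sum_{\pi_*\gamma\ne0}\mathbf x^\gamma\sum_{n>0}t_{\gamma,n}\hat y^n\Big).$$
Now compare $T_\ge$ and $T_\ge^f$ for $(V^\vee,-c)$ using Lemma 3.2, and dualize. By (3.2), replacing $(c,n)$ by $(-c,-n)$ changes the sign of $t_{\gamma,n}$. Hence
$$\mathbf P_{V,c}(T^\pi)=\mathbf L\exp\Big(-\sum_{\pi_*\gamma\ne0}\mathbf x^\gamma\sum_{n\le0}t_{\gamma,n}\hat y^n\Big).$$

Since $0\le b\le M$, each contributing term of the exponentials involves at most $M$ classes $\gamma$, each with $1\le h\cdot\pi_*\gamma\le M$. By (3.2) with $D=\pi^*h$, the function $n\mapsto t_{\gamma,n}$ is affine-linear on each residue class modulo $m_0$. So $\sum_{n>0}t_{\gamma,n}\hat y^n$ and $-\sum_{n\le0}t_{\gamma,n}\hat y^n$ become the same Laurent polynomial after multiplication by $(1-\hat y^{m_0})^2$. ∎

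### 3.3 Fourier–Mukai transforms

The functor $\Phi(E)=\operatorname{Cone}(\pi^*R\pi_*E\to E)$ is an autoequivalence. Up to line bundle twists, it is the inverse of the Poincaré transform of [BM]. Let $\Gamma$ be the group generated by $\Phi$, $\otimes\mathcal O(\sigma)$ and the shift. Its elements commute with twists by $\operatorname{Pic}S$ and act on the derived category of every fibre. In particular they preserve verticality and $b$.

A stable sheaf on a closed fibre, of rank $\rho$ and Euler characteristic $\chi$, has phase $\frac1\pi\arg(-\chi+i\rho)\in(0,1]$. Shifting by $[1]$ adds $1$ to the phase. Call these shifted sheaves *stable fibre objects*.

By [BuK, §4], $\Gamma$ permutes the stable fibre objects and preserves the order of their phases. It acts on $(\rho,\chi)$ through a surjection onto $\mathrm{SL}_2(\mathbb Z)$. The functor $\Phi$ acts by $(\rho,\chi)\mapsto(\rho-\chi,\chi)$ and sends phase $0$ to phase $\frac14$.

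For a phase $\phi$, let $D^{>\phi}$ consist of the complexes with no nonzero map to a stable fibre object of phase $\le\phi$. Testing against shifted skyscraper sheaves shows that $D^{>0}$ consists of the complexes in nonpositive degrees. So if $\Psi\in\Gamma$ sends $\phi$ to $0$, the heart $\mathcal A_\phi=\Psi^{-1}(\operatorname{Coh}X)$ depends only on $\phi$.

We have $D^{>0}\subset D^{>-1/2}\subset D^{>-1}$. Therefore $\mathcal A_{-1/2}=\langle\mathcal F,\mathcal T[-1]\rangle$ is a tilt of $\operatorname{Coh}X$. Here $\mathcal T$ consists of all sheaves with no nonzero map to a stable fibre sheaf with $\chi\le0$, and $\mathcal F=\mathcal T^\perp$. Note that $\mathcal T\cap\mathcal C=T^\pi$.

**Lemma 3.5.** *Let $V$ have rank $k$ and degree $-k'<0$, where $k+k'>M$. Let $E$ satisfy $E_{\rm gen}\cong V$, $c_1(E)=c$ and $b(E)\le M$. Then $E\in\mathcal P_{V,c}(T^\pi)$ if and only if $E$ lies in $\mathcal A_{-1/2}$ and has no nonzero vertical subobject there.*

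*Proof.* Let $G\in\mathcal T$ be vertical of dimension two. Then $\rho_Y(G)\ge1$. Also $\chi_Y(G)\ge1$, because $G|_Y$ is a nonzero member of $\mathcal T$ supported on fibres. Thus
$$k\chi_Y(G)+k'\rho_Y(G)>M.\tag{3.3}$$

Suppose $E\in\mathcal A_{-1/2}$ has no nonzero vertical subobject. Then it receives no nonzero map from a vertical object of $\mathcal A_{-1/2}$. The torsion of $\mathcal H^0E$ is such an object, so it vanishes. By Lemma 3.1, (3.1) and (3.3), the sheaf $\mathcal H^1E$ has dimension at most one. Hence $E\in\mathcal P(T^\pi)$.

Conversely, let $E\in\mathcal P(T^\pi)$. A nonzero subsheaf of $\mathcal H^0E$ has negative degree on the general fibre, so it is not in $\mathcal T$. Thus $\mathcal H^0E\in\mathcal F$ and $E\in\mathcal A_{-1/2}$.

Since $\mathcal A_{-1/2}\simeq\operatorname{Coh}X$, the object $E$ has a maximal vertical subobject. As $\mathcal H^0E$ is torsion-free, this subobject is $G[-1]$ for some $G\in\mathcal T$. An element of $\Gamma$ sends the quotient $E'$ to a torsion-free sheaf that is stable on the generic fibre. So $b(E')\ge0$ by Lemma 3.1. Now (3.1) and (3.3) force $G\in T^\pi$, and hence $G=0$. ∎

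We also need to follow Chern characters. Put
$$(\kappa_1,\kappa_2)=(\operatorname{ch}R\pi_*E,\ \operatorname{ch}L\sigma^*E)\in H^*(S,\mathbb Q)^2.$$
The functors $\Phi$ and $\otimes\mathcal O(\sigma)$ send this pair to $(e^{-L}\kappa_1,\kappa_2-\kappa_1)$ and $(\kappa_1+e^{-L}\kappa_2,e^{-L}\kappa_2)$ respectively. They also preserve the condition $c_1\in\mathbb Z\sigma+\pi^*\operatorname{Pic}S$.

Under this condition, Grothendieck–Riemann–Roch shows that $\kappa$ modulo $H^4(S)^2$ is equivalent to $(\operatorname{rk},c_1,\pi_*\operatorname{ch}_2)$. The two remaining coordinates record $(W\cdot\operatorname{ch}_2,\operatorname{ch}_3)$. Consequently:

**(∗)** Each $\Psi\in\Gamma$ acts invertibly on the data $(\operatorname{rk},c_1,\pi_*\operatorname{ch}_2)$. When these are fixed, it acts on $(W\cdot\operatorname{ch}_2,\operatorname{ch}_3)$ by an affine map whose linear part is its matrix in $\mathrm{SL}_2(\mathbb Z)$.

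### 3.4 Proof of Theorem B

Let $\beta$ be effective or zero, choose $M\ge h\cdot\beta$, and put $y=-p$. For rational $s\in[0,1]$, let $\mathbb K_s$ be the field of series in monomials $q^dy^n$, with $d\in\frac12\mathbb Z$ and $n\in\mathbb Z$, whose support is well ordered for the lexicographic order on $(d+sn,n)$. Thus $\mathbb K_0=\mathbb Q((y))((q^{1/2}))$. If two series lie in both $\mathbb K_s$ and $\mathbb K_{s'}$, their product is the same in both fields.

Write $s=l/k$ in lowest terms, and let $\phi(s)\in[0,\frac14]$ be the phase of $(\rho,\chi)=(l,-k)$. Let $\mathcal M_s$ consist of the objects $E\in\mathcal A_{\phi(s)}$ with $E_{\rm gen}\cong\mathcal O$, $c_1(E)=0$ and no nonzero vertical subobject. Let $\mathsf D^s_\beta$ be the Behrend-weighted count of those with $\operatorname{ch}E=(1,0,-\gamma,-n)$ and $\pi_*\gamma=\beta$, with monomial $q^{W\cdot\gamma}y^n$.

The objects of $\mathcal M_0$ are ideal sheaves, so $Z_\beta=\mathsf D^0_\beta/\mathsf D^0_0$. The series $\mathsf D^0_0$ lies in $\mathbb Q[[q,y]]$ and has constant term $1$ [To1, Theorem 6.9].

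**Step 1: one wall.** Let $s'=l'/k'<s=l/k$ be consecutive in the Farey sequence of order $M$. Then $lk'-l'k=1$ and $k+k'>M$. Choose $\Psi\in\Gamma$ with
$$(l,-k)\mapsto(0,-1),\qquad(l',-k')\mapsto(-1,0),\qquad\phi(s)\mapsto0 .$$
Then $\phi(s')\mapsto-\frac12$, and $V=\Psi(\mathcal O_X)_{\rm gen}$ is a stable bundle of rank $k$ and degree $-k'$.

Consider the objects of base class $\beta$ in $\mathcal M_s$ and $\mathcal M_{s'}$. By (∗) and Lemma 3.5, $\Psi$ identifies them with the objects of one fixed $\hat Q$-degree in $\mathcal P_{V,c}(0)$ and $\mathcal P_{V,c}(T^\pi)$ respectively, where $c$ depends on $\beta$. Up to a common monomial factor, the series correspond under
$$\hat q=q^{-l'}y^{k'},\qquad\hat y=q^{-l}y^k .$$
In particular $\mathsf D^s_\beta\in\mathbb K_s$, by Lemma 3.1. Proposition 3.4 becomes
$$R_s\,\mathsf D^s_\beta\,\mathbf E_s^{-1}=R_s\,\mathsf D^{s'}_\beta,\qquad R_s=\big(1-(q^{-l}y^k)^{m_0}\big)^{2M}.\tag{3.4}$$
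The series $\mathbf E_s$ does not depend on $\beta$, since it involves $c$ only through $c\cdot F=-k'$.

**Step 2: all walls.** Define $U_0=\mathsf D^0_0$ and $U_s=U_{s'}\mathbf E_s$. The series $U_s^{\pm1}$ have constant term $1$ and are supported in the cone spanned by the exponents of $q$ and $q^{-l}y^k$. So $U_{s'}^{-1}\in\mathbb K_{s'}\cap\mathbb K_s$.

Put $Z^s_\beta=\mathsf D^s_\beta/U_s\in\mathbb K_s$. Multiplying (3.4) by $U_{s'}^{-1}$ gives $R_sZ^s_\beta=R_sZ^{s'}_\beta$. For $\beta=0$ this shows inductively that $Z^s_0=1$, that is, $U_s=\mathsf D^s_0$. With the Laurent polynomial $R=\prod_{s>0}R_s$, we conclude that
$$R\,Z_\beta=R\,Z^1_\beta,\qquad Z^1_\beta=\mathsf D^1_\beta/\mathsf D^1_0 .\tag{3.5}$$

**Step 3: the endpoint.** We have $\mathcal A_{1/4}=\Phi(\operatorname{Coh}X)$. Let $I$ be an ideal sheaf with $\operatorname{ch}I=(1,0,-\gamma,-n)$ and $\pi_*\gamma=\beta$. From $[\Phi I]=[I]-[\pi^*R\pi_*I]$ we get
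$$\operatorname{ch}\Phi I=\big(1,\ \pi^*(\beta-L),\ -\gamma+(n+\tfrac12L^2-\tfrac12L\cdot\beta)F,\ -n\big).$$
So the objects of $\mathcal M_1$ are the complexes $\Phi I\otimes\pi^*\mathcal O(L-\beta)$. Writing $\iota=\iota(\beta)$, their Chern character is $(1,0,-\gamma+(n-\iota)F,\,-n+2\iota)$.

The substitution $p\mapsto p/q$ is a field isomorphism $\mathbb K_0\to\mathbb K_1$. Hence
$$Z^1_\beta(p,q)=q^{\iota}p^{-2\iota}Z_\beta(p/q,q).\tag{3.6}$$

**Step 4: theta functions.** Put $m=2(M!)^2$, with $M$ chosen so large that $N=\iota+Mm^2>0$. Each $R_s$ divides $(1-q^{sm}p^{-m})^{2M}$, and the integers $sm\in[1,m]$ are distinct. The product formula for $A$ therefore gives $A_m^M=R\cdot R'$ with $R'\in\mathbb K_0\cap\mathbb K_1$.

Multiply (3.5) by $R'$, and use (3.6) and the elliptic law for $A_m$. We find that $\varphi=A_m^MZ_\beta$ satisfies
$$\varphi(p,q)=q^Np^{-2N}\varphi(p/q,q)$$
coefficient by coefficient. So the coefficient of $q^dp^n$ depends only on $4Nd-n^2$ and on $n$ modulo $2N$. Since $d$ is bounded below on the support, so is $4Nd-n^2$. Thus every $q$-coefficient of $\varphi$ is a Laurent polynomial in $p$, and it is symmetric by (I).

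A series with these properties is determined by its coefficients of $p^0,\dots,p^N$. Such series therefore form a space of dimension at most $N+1$ over $\mathbb Q((q^{1/2}))$. The products $A^iB^{N-i}$ belong to it and are linearly independent modulo $q$, so they form a basis. ∎

## 4. The blow-up formula

We prove Theorem C. Smooth Weierstrass models with a given base and line bundle form a connected family, so we may choose their equations freely.

We use the degeneration formula for stable pairs [LW, MPT]. Suppose $X$ degenerates to $X_1\cup_\Sigma X_2$ with smooth total space. For a class $\gamma_i$ on $X_i$ with $\gamma_i\cdot\Sigma=d$, the relative virtual classes push forward to a series
$$v_{\gamma_i}\in H_{2c_1(X_i)\cdot\gamma_i}(\operatorname{Hilb}^d\Sigma)((y)).$$
The stable pair series of $X$ is the sum of the intersection numbers $y^{-d}\,v_{\gamma_1}\cdot v_{\gamma_2}$ over all splittings of the curve class. Here we sum over all classes with given degrees against line bundles on the total space.

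**First degeneration.** Let $o\in S$ be the blown-up point and $L'=L-e$. The systems $|4L'|$ and $|6L'|$ are base-point free. So we can choose $g_4',g_6'$ such that both $X'$ and the rational elliptic surface $\Sigma=X'|_e$ are smooth. View $g_i'$ as a section of $iL$ vanishing to order $i$ at $o$.

Blow up $(o,0)$ in $S\times\mathbb A^1_t$, with exceptional plane $P$, and put $\mathcal L=L-P$. For general $g_6\in H^0(S,6L)$, the equation
$$v^2=x^3+g_4'x+g_6'+t^6g_6$$
defines a Weierstrass model with line bundle $\mathcal L$. Its fibre at $t=0$ is $X'\cup_\Sigma X''$, where $X''\to P$ is a Weierstrass model with line bundle $\mathcal O(1)$.

The threefold $X''$ is smooth along its smooth Cartier divisor $\Sigma$. It is smooth elsewhere by generic smoothness, since $g_6(o)$ is a general constant. Both components are smooth Cartier divisors in the total space, so the total space is smooth near $t=0$. The nearby fibres are Weierstrass Calabi–Yau threefolds over $S$.

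The key point is that $c_1(X')=0$ and $c_1(X'')=2\Sigma$. Hence $v_{\gamma_1}$ is a multiple of the point class of $\operatorname{Hilb}^d\Sigma$, and $v_{\gamma_2}$ is a multiple of its fundamental class. Each side contributes only a scalar.

Weight curve classes by $q$ raised to their degree against $\sigma+\frac12\mathcal L$. Let $r_\alpha\in\mathbb K_0$ be the total scalar of $(X',\Sigma)$ in base class $\alpha$. Let $c_d\in\mathbb K_0$ be the total scalar of $(X'',\Sigma)$ in base degree $d$, multiplied by $y^{-d}$. Then
$$\mathsf{PT}^X_\beta=\sum_{d\ge0}c_d\,r_{\beta-de}.\tag{4.1}$$
The sum is finite, since $\beta-de$ is not effective for large $d$.

**Second degeneration.** Degenerate $X'$ to the normal cone of $\Sigma$. The new component is $\mathbb P(\mathcal O\oplus K_\Sigma)$, whose anticanonical class is twice the gluing divisor. So it too contributes only scalars. Its curves project to nonnegative multiples of $e$ in $S'$. Hence, for $m\ge0$,
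$$\mathsf{PT}^{X'}_{\beta-me}=\sum_{d\ge m}w_{m,d}\,r_{\beta-de}.\tag{4.2}$$
Here $w_{m,d}\in\mathbb K_0$ collects the classes that have degree $d$ on the gluing divisor and project to $(d-m)e$.

The $q^0$-coefficient of $w_{m,m}$ comes from $m$ times the ruling. In this class the least Euler characteristic is $m$. The corresponding pairs are pulled back from length-$m$ subschemes of $\Sigma$, so the relative moduli space is $\operatorname{Hilb}^m\Sigma$, smooth of the expected dimension. This coefficient is therefore $1+O(y)$, and $w_{m,m}\neq0$.

**Conclusion.** Invert the triangular system (4.2) over $\mathbb K_0$ and substitute into (4.1). This gives
$$\mathsf{PT}^X_\beta=\sum_m\tilde a_m\,\mathsf{PT}^{X'}_{\beta-me},\qquad\tilde a_m=\sum_{d\le m}c_d\,(w^{-1})_{d,m}.$$
The smooth pairs $(X'',\Sigma)$ form a single connected family. So $c_d$, $w_{m,d}$ and $\tilde a_m$ do not depend on $S$. Taking $\beta=0$ gives $\mathsf{PT}^X_0=\tilde a_0\mathsf{PT}^{X'}_0$. Theorem C follows with $a_m=\tilde a_m/\tilde a_0$. ∎

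## 5. Modularity

Say that $H\in\mathbb K_0$ has *type* $(\iota,\varepsilon)$ if $\eta^{12\varepsilon}H$ is a quotient of bihomogeneous elements of $J$, of total weight $6\varepsilon$ and index $\iota$. Such an $H$ is a meromorphic function of $(\tau,z)\in\mathbb H\times\mathbb C$. Call it *regular* if it has no pole along any divisor $\{\tau_0\}\times\mathbb C$.

Types add under multiplication. Regularity is preserved by products, and by sums of series of equal type. Call $Z_\beta$ *good* if it is regular of type $(\iota(\beta),L\cdot\beta)$.

**Lemma 5.1.** *If $Z_\beta$ is good, then it has the form stated in Theorem A.*

*Proof.* By Theorem B,
$$\varphi:=\eta^{12L\cdot\beta}A_m^MZ_\beta=\sum_if_iA^iB^{N-i}.$$
Since $L$ is nef, so is $\sigma+\pi^*L$. Hence $\varphi$ contains only nonnegative integral powers of $q$, and $f_i\in\mathbb Q[[q]]$.

By hypothesis $\varphi$ is a quotient of elements of $J$. Polynomial division in $A$ and $B$ then shows that the $f_i$ are meromorphic modular forms. The functions $A^iB^{N-i}$ remain linearly independent at every $\tau_0$, so regularity excludes poles of the $f_i$. Thus $\varphi\in J$.

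The poles of $Z_\beta$ therefore lie on torsion sections $z\in\mathbb Q+\mathbb Q\tau$. By (I), the pole along $z=1/k$ has order at most $2m_k(\beta)$. The Jacobi group acts transitively on the sections of exact order $k$, so the same bound holds along all of them. Finally, $A_j$ vanishes to second order along these sections whenever $k\mid j$. So $\varphi_\beta$ is holomorphic. It has no negative powers of $q$, and hence it is a weak Jacobi form. ∎

**Lemma 5.2.** *All $Z_\beta$ of a Schoen threefold are good. So are the series $Z_{kf}$ over $\mathbb P^1\times\mathbb P^1$.*

*Proof.* In the Schoen case, write $\varphi=\sum f_iA^iB^{N-i}$ as above. By (II), $\varphi$ is Jacobi-like of index $N$. Suppose $f_0,\dots,f_{j-1}$ are modular forms of the appropriate weights. Then $\sum_{i\ge j}f_iA^iB^{N-i}$ is Jacobi-like, and its $u^{2j}$-coefficient $(-1)^j12^{N-j}f_j$ is modular. By induction $\varphi\in J$.

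In the second case, (2.1) and (2.2) show that the $Q^k$-coefficient of $\log\sum_jZ_{jf}Q^j$ is the Hecke transform
$$\frac1k\sum_{ad=k}\ \sum_{b\bmod d}\psi\Big(\frac{a\tau+b}d,\,az\Big).$$
This has weight $0$ and index $-k$ [EZ, §4]. Multiplying it by $\Delta^kA_k$ gives a weak Jacobi form. So it is regular of type $(-k,2k)$, and exponentiating proves the claim. ∎

The next lemma controls the series by which we will have to divide.

**Lemma 5.3.** *Let $\ell_1,\dots,\ell_8$ be $(-1)$-curves in the base of a Schoen threefold, and put $\mathcal E_k=\sum_iZ_{k\ell_i}$. Then $\mathcal E_1=-8E_4/(\eta^{12}A)$. For $k\ge2$, the series $\mathcal E_k$ is nonzero and $1/\mathcal E_k$ is regular.*

*Proof.* Let $\ell$ be one of the curves. By Lemmas 5.1 and 5.2, $\eta^{12}AZ_\ell$ has weight $4$ and index $0$, so it is a multiple of $E_4$. The lowest power of $q$ in $Z_\ell$ comes from the single curve $\sigma(\ell)$. This curve has normal bundle $\mathcal O(-1)^{\oplus2}$ and contributes $(2-p-p^{-1})^{-1}$. So $Z_\ell=-E_4/(\eta^{12}A)$.

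Let $k\ge2$. The class $k\ell$ decomposes only into multiples of $\ell$. By (2.1), the only term of $Z_{k\ell}$ with a pole at $p=e^{2\pi i/k}$ is $\frac1kZ_\ell(p^k,q^k)$. So the coefficient of $(z-1/k)^{-2}$ in $\mathcal E_k$ is a nonzero constant times $E_4(k\tau)/\eta(k\tau)^{12}$.

Suppose $\tau_0$ lies in the standard fundamental domain. Then $\operatorname{Im}(k\tau_0)\ge\sqrt3$, whereas all zeros of $E_4$ have imaginary part at most $\sqrt3/2$. Thus $\mathcal E_k$ does not vanish along $\{\tau_0\}\times\mathbb C$. By modularity the same holds for every $\tau_0$. ∎

**Proposition 5.4.** *Each $a_k$ is regular of type $(k(k-1)/2,\ k)$.*

*Proof.* Blow up the eight base points of a general pencil of $(2,2)$-curves on $\mathbb P^1\times\mathbb P^1$, one at a time. The intermediate surfaces are del Pezzo and the last is rational elliptic. Write $Z'$ for the series of the resulting Schoen threefold. Applying Theorem C eight times gives
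$$Z_{kf}=\sum_{m_1,\dots,m_8\ge0}a_{m_1}\cdots a_{m_8}\,Z'_{kf-\sum m_ie_i}.$$

The eight points lie on distinct fibres of the ruling, so only terms with $\sum m_i\le k$ occur. The classes $\ell_i=f-e_i$ are $(-1)$-curves. Separating the terms with some $m_i=k$, we get for $k\ge1$
$$a_k\,\mathcal E_k=Z_{kf}-\sum_{m_1,\dots,m_8<k}a_{m_1}\cdots a_{m_8}\,Z'_{kf-\sum m_ie_i}.\tag{5.1}$$
For each blow-up we have
$$\iota(\beta-me)=\iota(\beta)-\tfrac12m(m-1),\qquad L'\cdot(\beta-me)=L\cdot\beta-m.\tag{5.2}$$

By induction and Lemma 5.2, the right side of (5.1) is regular of type $(-k,2k)$. The series $\mathcal E_k$ has type $(-k(k+1)/2,k)$, so $a_k$ has the stated type. For $k\ge2$ it is regular by Lemma 5.3.

For $k=1$, the right side is $Z_f-Z'_f$. All curves in $|f|$ are reduced with at most two components. By Lemma 5.1, $\Delta A^2(Z_f-Z'_f)$ is therefore a weak Jacobi form of weight $8$ and index $1$. It is a combination of $E_4^2B$ and $E_4E_6A$, so it is divisible by $E_4$. Thus
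$$a_1=\frac{\alpha E_4B+\alpha'E_6A}{\eta^{12}A}\tag{5.3}$$
for constants $\alpha,\alpha'$, and $a_1$ is regular. ∎

**Proof of Theorem A.** By Lemma 5.1 it suffices to show that every $Z_\beta$ is good. For Schoen threefolds this is Lemma 5.2.

A del Pezzo surface can be blown up repeatedly, through del Pezzo surfaces, to a rational elliptic surface. By Theorem C, Proposition 5.4 and (5.2), goodness in all classes descends along each blow-up. This settles del Pezzo bases.

If $e(X)\ne0$, then $S$ is weak del Pezzo by Lemma 2.1, so it deforms to a del Pezzo surface. The sections $g_4,g_6$ extend over the deformation because $H^1(S,iL)=0$. The series $Z_\beta$ are deformation invariant, so they are good. ∎

**Proof of the Corollary.** The series $A_j/u^2$ is invertible as a power series in $u$ with quasimodular coefficients. So Theorem A shows that $\eta^{12L\cdot\beta}Z_\beta$ is Jacobi-like of weight $6L\cdot\beta$, with
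$$\partial_{G_2}Z_\beta=\beta\cdot(\beta-L)\,u^2Z_\beta.$$
Taking the logarithm in (2.1) gives both statements. ∎

## 6. A numerical check

This section is not used in the proofs. Apply Theorem C to $\mathbb F_1\to\mathbb P^2$ and the line class $H=e+f$. It gives
$$Z^{\mathbb P^2}_H=Z^{\mathbb F_1}_H+a_1Z^{\mathbb F_1}_f.$$
With $x=(2-p-p^{-1})^{-1}$, the leading $q$-coefficients of these three series are $3x$, $3x-2x^2$ and $-2x$. This fixes the constants in (5.3):
$$a_1=\frac{E_4B-E_6A}{12\,\eta^{12}A}.$$
Then $\mathsf G^{\mathbb P^2}_H-\mathsf G^{\mathbb F_1}_H=(Z_e+a_1)\psi$, whose genus zero part is
$$\frac{E_2E_4-E_6}{12\,\eta^{12}}\cdot\frac{-2E_4E_6}{\Delta}=q^{-3/2}\,(-120q+25200q^2+\cdots).$$
This agrees with the numbers from mirror symmetry, which are $3,-1080,143370$ over $\mathbb P^2$ and $3,-960,118170$ over $\mathbb F_1$.
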